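# A weakly infinite-dimensional compactum whose square is strongly infinite-dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a weakly infinite-dimensional compact metric space whose square is strongly infinite-dimensional. We also construct a weakly infinite-dimensional compactum of infinite dimension and integral cohomological dimension 2. Thus a cell-like image of $S^5$ can be weakly infinite-dimensional without being finite-dimensional. Finally, we show that the Valov–West theorem on Hilbert cube manifold bundles holds over a compactum if and only if that compactum has property $C$. In particular, it fails over some weakly infinite-dimensional compactum.

## 1. Introduction

A *compactum* is a compact metrizable space, maps are continuous, and $Q$ is the Hilbert cube. A map is *light* if its nonempty fibres are zero-dimensional.

A sequence of pairs $(A_i^-,A_i^+)$ of disjoint closed sets in a compactum $X$ is *inessential* if there are partitions $L_i$ between $A_i^-$ and $A_i^+$ with $\bigcap_i L_i=\varnothing$. Following Alexandroff, $X$ is *weakly infinite-dimensional* (w.i.d.) if every infinite sequence of such pairs is inessential. Otherwise $X$ is *strongly infinite-dimensional*.

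The space $X$ is a *$C$-space* if, for every sequence of open covers $\mathcal U_i$, there are disjoint open families $\mathcal V_i$ refining $\mathcal U_i$ that together cover $X$. Countable-dimensional compacta are $C$-spaces, and $C$-spaces are w.i.d. [AG]. R. Pol's solution of Alexandroff's problem [P1] is a compact $C$-space that is not countable-dimensional.

### Previous results

Several basic theorems have been extended from finite-dimensional compacta to $C$-spaces. Whether they extend to w.i.d. compacta has remained open. See [En, Chapter 6], [Fe] and [P2] for background.

**Products and light maps.** The product of a w.i.d. compactum and a compact $C$-space is w.i.d. So is every compactum with a light map to a compact $C$-space [HY], [En]. Counterexamples to productivity were known only for noncompact spaces. E. Pol gave one [EP], and van Mill and R. Pol constructed a complete separable $C$-space with strongly infinite-dimensional square [MP]. Since products of compact $C$-spaces are w.i.d., a compact example must fail property $C$.

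**Cohomological dimension.** By Ancel's work [An], $\dim X=\dim_{\mathbb Z}X$ for compact $C$-spaces, and a cell-like map of a compactum onto a $C$-space cannot raise dimension. Dranishnikov [D1] constructed an infinite-dimensional compactum of finite cohomological dimension. Dydak and Walsh [DW] lowered the cohomological dimension to 2. No such example was known to be w.i.d.

**Hilbert cube fibrations.** An ANR-fibration with compact $Q$-manifold fibres over a finite-dimensional compactum is locally trivial, but some restriction on the base is necessary [CF], [TW]. Valov and West [VW] proved local triviality over paracompact, locally compact $C$-spaces.

### New results

We show that none of these theorems extends to w.i.d. compacta.

**Theorem A.** *There is a w.i.d. compactum $X$ such that $X\times X$ is strongly infinite-dimensional. There is also a light map of a strongly infinite-dimensional compactum onto a w.i.d. compactum.*

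**Theorem B.** *There is a w.i.d. compactum $X$ with $\dim X=\infty$ and $\dim_{\mathbb Z}X=2$. There is a cell-like map of $S^5$ onto an infinite-dimensional w.i.d. compactum.*

**Corollary C.**

1. *There is a w.i.d. compactum that is not a $C$-space.*
2. *There is an infinite-dimensional w.i.d. compactum with no closed subset of finite positive dimension.*

Borst announced statement (1) in a preprint [Bo], which is cited in [BD]. I have not seen that preprint and know of no published version. The question is listed as open both before and after it [U2], [St]. I claim only an independent proof of (1). Statement (2) gives a w.i.d. version of Henderson's example [He].

**Theorem D.** *For a compactum $B$ the following are equivalent.*

1. *$B$ is a $C$-space.*
2. *Every locally compact ANR-fibration over $B$ with compact $Q$-manifold fibres is locally trivial.*
3. *Every compact AR-fibration over $B$ with all fibres homeomorphic to $Q$ is locally trivial.*

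*In particular, (2) and (3) fail over some w.i.d. compactum.*

The implication (1)$\Rightarrow$(2) is the theorem of Valov and West. We prove the converse.

### Method

The main tool is a factorization theorem for free actions of the Cantor group (Section 2). It gives a closed set that contains most of every orbit and on which the orbit map factors through a w.i.d. compactum. We combine it with Borsuk–Ulam theorems which force every closed set meeting all orbits to be large.

The only algebraic topology used for Theorem A is the mod 2 Euler class, in a computation of the kind found in [FH]. Theorem B also uses the generalized Sullivan conjecture, in an equivariant version of the Dydak–Walsh construction. The device of treating countably many requirements on disjoint levels of one function comes from constructions of hereditarily infinite-dimensional spaces [RSW], [Le].

We use the following standard reformulation. In a compactum $X$, a sequence $(A_i^-,A_i^+)$ is inessential if and only if, for some $N$, there is a map
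$$
(\varphi_1,\dots,\varphi_N):X\to\mathbb R^N\setminus\{0\}
\quad\text{with }\varphi_i<0\text{ on }A_i^-\text{ and }\varphi_i>0\text{ on }A_i^+ .
\tag{1.1}
$$
Indeed, the zero sets of such functions are partitions. Conversely, if partitions have empty intersection, then finitely many of them do, and we take signed distances to these (with value $\pm1$ for an empty partition). Closed subspaces and finite disjoint unions of w.i.d. compacta are w.i.d.

## 2. The factorization theorem

Let $\mathbb N=\{1,2,\dots\}$ and $\Gamma=\{\pm1\}^{\mathbb N}$. Split $\mathbb N$ into consecutive blocks $I_1,I_2,\dots$ with $|I_c|=c+1$, and put $H_c=\{\pm1\}^{I_c}$. Then
$$
\Gamma=\prod_{c\ge1}H_c,\qquad \sum_{c\ge1}\frac1{|H_c|}=\frac12 .
$$
Spheres are Euclidean unit spheres, and Haar measures have total mass 1.

**Theorem 2.1.** *Let $\Gamma$ act continuously on a compactum $E$. Suppose there are maps $p_a:E\to S^{d_a}$, $a\in\mathbb N$, with $p_a(\gamma y)=\gamma_a\,p_a(y)$. Let $\Theta\subset\mathbb N$ be infinite, let $G=\prod_{c\in\Theta}H_c\le\Gamma$, and let $q:E\to K$ be a $G$-invariant map to a compactum.*

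*Then there are a closed set $U\subset E$, a w.i.d. compactum $X$, and maps*
$$
U\xrightarrow{\ \sigma\ }X\xrightarrow{\ \pi\ }K,\qquad \pi\sigma=q|_U,
$$
*with the following properties.*

* **(a)** *For every $y\in E$, the set $\{g\in G: gy\notin U\}$ has Haar measure at most $\sum_{c\in\Theta}1/|H_c|$.*
* **(b)** *If $y\in U$, $q(y')=q(y)$, and $p_a(y')=p_a(y)$ for all $a\in\mathbb N$, then $y'\in U$ and $\sigma(y')=\sigma(y)$.*
* **(c)** *If each $p_a$ takes finitely many values on each fibre of $q$, then $\pi$ is light.*

*Proof.* We call the elements of $\Theta$ *colours*. For each colour $c$ put
$$
v_c=(p_a)_{a\in I_c}:E\to\mathbb R^{n_c},\qquad n_c=\sum_{a\in I_c}(d_a+1).
$$
If $h\in H_c$ and $h\ne1$, then
$$
|v_c(hy)-v_c(y)|\ge2,\qquad v_{c'}(hy)=v_{c'}(y)\quad\text{for }c'\ne c.
\tag{2.1}
$$

**Step 1: a w.i.d. compactum over $K$.** Choose a function $\kappa:\mathbb N\to\Theta$ taking each value infinitely often, and call $\kappa(l)$ the colour of $l$. Put
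$$
\Omega=K\times\prod_{l\ge1}S^{\,n_{\kappa(l)}-1},
$$
and write its points as $(k,s_1,s_2,\dots)$. Choose a countable dense set $\mathcal F\subset C(\Omega,\mathbb R)$ whose members depend only on $k$ and finitely many $s_l$. Enumerate it by the colours: $\mathcal F=\{f_c:c\in\Theta\}$.

A *task* is a tuple $(c;g_2,\dots,g_{n_c})$ with $c\in\Theta$ and $g_i\in\mathcal F$. There are countably many tasks. Assign to each task an index $l$ of colour $c$ so large that $f_c,g_2,\dots,g_{n_c}$ depend only on $k,s_1,\dots,s_{l-1}$. Use distinct indices for distinct tasks. For this index put
$$
F_l=(f_c-2^{-l},\,g_2,\dots,g_{n_c}):\Omega\to\mathbb R^{n_c}.
$$
If $l$ is assigned to no task, put $F_l=(1,0,\dots,0)\in\mathbb R^{n_{\kappa(l)}}$. In either case $F_l$ is a function of $k,s_1,\dots,s_{l-1}$.

Let $\delta_l=2^{-l-2}$. The intervals $(2^{-l}-\delta_l,\,2^{-l}+\delta_l)$ are pairwise disjoint. Looking at the first coordinate of $F_l$, we obtain:

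> $(\ast)$ At any point of $\Omega$, the inequality $|F_l|<\delta_l$ holds for at most one index $l$ of each colour.

Define the closed set
$$
X_0=\{\omega\in\Omega:\ \text{for all } l,\ \text{if } |F_l(\omega)|>\delta_l\ \text{then } s_l=F_l(\omega)/|F_l(\omega)|\}.
$$

We claim that $X_0$ is w.i.d. Let $(A_i^-,A_i^+)$, $i\in\mathbb N$, be pairs of disjoint closed sets in $X_0$. By density there is a colour $c$ with $f_c\le-1$ on $A_1^-$ and $f_c\ge2$ on $A_1^+$. For $2\le i\le n_c$, choose $g_i\in\mathcal F$ with $g_i\le-1$ on $A_i^-$ and $g_i\ge1$ on $A_i^+$. Let $l$ be the index of the resulting task.

For $i\le n_c$ we have $|F_l|\ge1>\delta_l$ on $A_i^-\cup A_i^+$, so $s_l=F_l/|F_l|$ there. Hence the $i$th coordinate of $s_l$ is negative on $A_i^-$ and positive on $A_i^+$. The map $s_l:X_0\to S^{n_c-1}$ therefore satisfies (1.1). This proves the claim.

**Step 2: a partial lift of $q$.** We define closed sets $E=U_0\supset U_1\supset\cdots$ and maps $\sigma_l:U_l\to S^{n_{\kappa(l)}-1}$ recursively. For $y\in U_{l-1}$ put
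$$
z_l(y)=F_l\bigl(q(y),\sigma_1(y),\dots,\sigma_{l-1}(y)\bigr),\qquad
r_l(y)=\max\{\delta_l-|z_l(y)|,\,0\}.
$$
Then set
$$
U_l=\{y\in U_{l-1}:\ |z_l(y)-r_l(y)v_{\kappa(l)}(y)|\ge r_l(y)\},
\qquad
\sigma_l=\frac{z_l-r_lv_{\kappa(l)}}{|z_l-r_lv_{\kappa(l)}|}.
$$
The denominator does not vanish on $U_l$. Where $r_l>0$ it is at least $r_l$, and where $r_l=0$ it equals $|z_l|\ge\delta_l$.

Put $U=\bigcap_lU_l$ and $\sigma=(q,\sigma_1,\sigma_2,\dots):U\to\Omega$. If $|z_l|>\delta_l$, then $r_l=0$ and $\sigma_l=z_l/|z_l|$. So $X=\sigma(U)$ is a closed subset of $X_0$ and is w.i.d. Let $\pi:X\to K$ be the projection.

Property (b) is clear from the recursion. Moreover, $\sigma_l(y)$ depends only on $q(y)$ and $v_{\kappa(1)}(y),\dots,v_{\kappa(l)}(y)$. Under the hypothesis of (c), every fibre of $\pi$ therefore lies in a product of finite sets. This proves (c).

**Step 3: the measure estimate.** Say that $y$ *fails at $l$* if $y\in U_{l-1}\setminus U_l$. In that case
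$$
r_l(y)>0\qquad\text{and}\qquad \left|v_{\kappa(l)}(y)-\frac{z_l(y)}{r_l(y)}\right|<1 .
\tag{2.2}
$$

*Claim. In each $H_c$-orbit, at most one point fails at an index of colour $c$.*

Suppose $y$ and $y'$ lie in one $H_c$-orbit and fail at indices $l\le l'$, respectively, both of colour $c$. Both points lie in $U_{l-1}$, and $q(y)=q(y')$. Since $r_l(y)>0$, property $(\ast)$ gives $r_m(y)=0$ for all $m<l$ of colour $c$.

We show by induction that $\sigma_m(y)=\sigma_m(y')$ for all $m<l$. If this holds below $m$, then $z_m$ and $r_m$ agree at the two points. The term $r_mv_{\kappa(m)}$ also agrees: by (2.1) if $\kappa(m)\ne c$, and because $r_m=0$ if $\kappa(m)=c$. This completes the induction.

It follows that $z_l(y')=z_l(y)$ and $r_l(y')=r_l(y)>0$. Since also $r_{l'}(y')>0$, property $(\ast)$ forces $l'=l$. By (2.2), the vectors $v_c(y)$ and $v_c(y')$ lie in one open ball of radius 1. Now (2.1) gives $y=y'$, proving the claim.

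Fix $y\in E$. Let $D_c$ be the Borel set of those $g\in G$ for which $gy$ fails at an index of colour $c$. The action of $H_c$ is free by (2.1), so the claim shows that $D_c$ meets each coset of $H_c$ at most once. The $H_c$-translates of $D_c$ are thus disjoint, and $D_c$ has measure at most $1/|H_c|$. Since $\{g:gy\notin U\}=\bigcup_{c\in\Theta}D_c$, we obtain (a). $\square$

## 3. The product problem

Let $\Gamma_a=\{\pm1\}^a$, regarded as the quotient of $\Gamma$ onto its first $a$ coordinates. Let $W_a$ be the space of functions $\Gamma_a\to\mathbb R$, with the action $(\gamma w)(\alpha)=w(\alpha\gamma)$. It contains the invariant cube $[-1,1]^{\Gamma_a}$. In this section put $d_a=a2^a$ and
$$
Y=\prod_{a\ge1}\Bigl(S^{d_a}\times[-1,1]^{\Gamma_a}\Bigr),\qquad
\gamma\cdot(x_a,w_a)_a=(\gamma_ax_a,\ \gamma w_a)_a .
$$
This action is free, and the projections $p_a(y)=x_a$ satisfy the hypothesis of Theorem 2.1. Define
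$$
u_i:Y\to[-1,1],\qquad u_i(y)=w_i(1),
$$
where $1$ is the identity of $\Gamma_i$. Note that $u_i(\gamma y)=w_i(\gamma)$.

**Lemma 3.1.** *Let $\varphi_1,\dots,\varphi_N:Y\to\mathbb R$ be maps with $\varphi_i=u_i$ wherever $|u_i|=1$. Then their common zero set contains an entire $\Gamma$-orbit.*

*Proof.* Suppose not. By compactness, $\max_{i,\gamma}|\varphi_i(\gamma y)|$ has a positive lower bound on $Y$. For $J\ge N$ let
$$
Y_J=\prod_{a\le J}\bigl(S^{d_a}\times[-1,1]^{\Gamma_a}\bigr).
$$
For large $J$ we can replace the $\varphi_i$ by close uniform approximations that factor through $Y_J$. Also put $\varphi_i=u_i$ for $N<i\le J$. We then have maps $\varphi_1,\dots,\varphi_J:Y_J\to\mathbb R$ such that

* $\varphi_iu_i>0$ wherever $|u_i|=1$;
* no $\Gamma_J$-orbit lies in their common zero set.

Define $\Gamma_J$-equivariant maps $\Phi,\Phi_0:Y_J\to W_J^{\oplus J}$ by
$$
\Phi(y)_i(\gamma)=\varphi_i(\gamma y),\qquad \Phi_0(y)_i(\gamma)=u_i(\gamma y).
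$$
Then $\Phi$ has no zero. Let $\partial Y_J$ be the set where some cube coordinate $w_i(\alpha)$ equals $\pm1$. At each point of $\partial Y_J$, some coordinate of $\Phi$ and the same coordinate of $\Phi_0$ have the same nonzero sign. So the linear homotopy from $\Phi$ to $\Phi_0$ has no zero on $\partial Y_J$.

For $S\subset\{1,\dots,J\}$ let $\chi_S(\gamma)=\prod_{a\in S}\gamma_a$. The representation $W_J$ is the sum of all the characters $\chi_S$. Its subspace $W_i$ is the sum of those with $S\subset\{1,\dots,i\}$. Therefore
$$
W_J^{\oplus J}=V\oplus V',\qquad V=\bigoplus_{i\le J}W_i,\qquad
V'=\bigoplus_{S\ne\varnothing}\chi_S^{\oplus(\max S-1)},
$$
and $\Phi_0(y)=\bigl((w_1,\dots,w_J),0\bigr)$.

Let $\xi$ and $\xi'$ be the vector bundles associated with $V$ and $V'$ over $R=\prod_{a\le J}\mathbb RP^{d_a}$. We have
$$
H^*(R;\mathbb F_2)=\mathbb F_2[t_1,\dots,t_J]/(t_1^{d_1+1},\dots,t_J^{d_J+1}).
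$$
The line bundle of $\chi_S$ has first Stiefel–Whitney class $t_S=\sum_{a\in S}t_a$. So the mod 2 Euler class of $\xi'$ is
$$
e(\xi')=\prod_{a=1}^J\ \prod_{S\subset\{1,\dots,a-1\}}(t_a+t_S)^{a-1}.
$$
In the lexicographic order with $t_J>\dots>t_1$, the leading monomial of this polynomial is $\prod_at_a^{(a-1)2^{a-1}}$. Since $(a-1)2^{a-1}\le d_a$, we get $e(\xi')\ne0$.

The pair $(M,\partial M)=(Y_J/\Gamma_J,\ \partial Y_J/\Gamma_J)$ consists of the disc and sphere bundles of $\xi$ for the supremum norm. Let $T$ be the total space of $\xi\oplus\xi'$, and let $T^\times$ be the complement of its zero section. The maps $\Phi$ and $\Phi_0$ induce homotopic maps of pairs
$$
(M,\partial M)\to(T,T^\times).
$$
The first has image in $T^\times$, so it pulls the Thom class back to zero. The second pulls it back to $\theta_\xi\smile e(\xi')$, where $\theta_\xi$ is the Thom class of $\xi$. That class is nonzero by the Thom isomorphism, a contradiction. $\square$

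**Corollary 3.2.** *Every closed set $Z\subset Y$ meeting all $\Gamma$-orbits is strongly infinite-dimensional.*

*Proof.* Suppose the pairs $A_i^\pm=Z\cap u_i^{-1}(\pm1)$ form an inessential sequence. Take $\varphi_1,\dots,\varphi_N$ on $Z$ as in (1.1). After multiplying by a large constant and truncating to $[-1,1]$, we have $\varphi_i=\pm1$ on $A_i^\pm$. By Tietze's theorem, $\varphi_i$ extends over $Y$ with $\varphi_i=u_i$ wherever $|u_i|=1$. The common zero set of the extensions misses $Z$, so it contains no orbit. This contradicts Lemma 3.1. $\square$

**Proof of Theorem A.** Let
$$
G=\prod_{c\text{ odd}}H_c,\qquad G'=\prod_{c\text{ even}}H_c,
$$
so that $\Gamma=G\times G'$. Apply Theorem 2.1 to the two orbit maps $Y\to Y/G$ and $Y\to Y/G'$. We obtain closed sets $U,U'\subset Y$, w.i.d. compacta $X_1,X_2$, and factorizations of the restricted orbit maps
$$
U\xrightarrow{\sigma}X_1\to Y/G,\qquad U'\xrightarrow{\sigma'}X_2\to Y/G'.
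$$

Put $Z=U\cap U'$. By (a) and Fubini's theorem, for each $y\in Y$ the set $\{\gamma\in\Gamma:\gamma y\notin Z\}$ has measure at most
$$
\sum_{c\text{ odd}}\frac1{|H_c|}+\sum_{c\text{ even}}\frac1{|H_c|}=\frac12 .
$$
So $Z$ meets every orbit, and it is strongly infinite-dimensional by Corollary 3.2.

The map $(\sigma,\sigma'):Z\to X_1\times X_2$ is injective. Indeed, if $y$ and $y'$ have the same image, then $y'=gy=g'y$ for some $g\in G$ and $g'\in G'$. The action is free, so $g=g'\in G\cap G'=\{1\}$.

Thus $X_1\times X_2$ contains a closed copy of $Z$. The compactum $X=X_1\sqcup X_2$ is w.i.d., and $X\times X$ is strongly infinite-dimensional.

Finally, each fibre of $\sigma|_Z$ lies in a $G$-orbit, which is a Cantor set. So $\sigma|_Z$ is a light map onto the w.i.d. compactum $\sigma(Z)$. $\square$

## 4. Cohomological dimension

We now need an analogue of Lemma 3.1 whose orbit space has cohomological dimension at most 2.

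**Proposition 4.1.** *There are a compactum $B$ with $\dim_{\mathbb Z}B\le2$ and maps $\ell_a:B\to\mathbb RP^{d_a}$, $a\ge0$, with $d_0=3$ and all $d_a$ finite, such that the following holds. Let*
$$
E=\Bigl\{(b,x_0,x_1,\dots)\in B\times\prod_{a\ge0}S^{d_a}:\ [x_a]=\ell_a(b)\text{ for all }a\Bigr\}.
$$
*Let $\Gamma$ act on $E$ by changing the signs of $x_1,x_2,\dots$, and let $\tau$ change the sign of $x_0$. Then every map $\varphi:E\to\mathbb R^3$ with $\varphi\tau=-\varphi$ vanishes on an entire $\Gamma$-orbit.*

### 4.1. Results used from homotopy theory

Mapping spaces below are simplicial, and topological spaces appearing in them are replaced by their singular complexes. Write $\widehat S$ for the Bousfield–Kan $\mathbb F_2$-completion of $S$. It is functorial, so a group acting on $S$ acts on $\widehat S$. We use two known results.

**(H1)** [BK] The completion is the limit of a functorial tower of Kan fibrations between Kan complexes. If $S$ is a sphere of dimension at least 2, then:

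* the stages of the tower are connected and have finite homotopy groups;
* $S\to\widehat S$ is a mod 2 homology equivalence;
* $\widehat S\to\operatorname{Map}(L,\widehat S)$ is a weak equivalence whenever $L$ has the mod 2 homology of a point.

**(H2)** (The generalized Sullivan conjecture [Ca], [DMN], [La].) Let $C_2$ be the group of order 2. For a finite $C_2$-complex $S$, the natural map
$$
\widehat{S^{C_2}}\to\operatorname{Map}_{C_2}(S^\infty,\widehat S)
$$
is a weak equivalence. For the trivial action this is Miller's theorem [Mi], in the form $\widehat S\simeq\operatorname{Map}(\mathbb RP^\infty,\widehat S)$.

We also use the standard properties of equivariant mapping spaces with free source. If a finite group $\Lambda$ acts freely on a simplicial set $A$, then $\operatorname{Map}_\Lambda(A,-)$ preserves Kan fibrations and weak equivalences between Kan complexes. Here the maps are equivariant, and both notions refer to the underlying simplicial sets. In the source variable, inclusions go to Kan fibrations and homotopy pushouts go to homotopy pullbacks.

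### 4.2. An obstruction and two ways to preserve it

For $J\ge0$, a *$J$-marked space* is a space $P$ with maps $\ell_a:P\to\mathbb RP^{d_a}$ for $0\le a\le J$, where $d_0=3$. We allow $d_J=\infty$ in the proof of Lemma 4.3 and in the use made there of Lemma 4.2. Pulling back the double covers gives a principal covering $\widetilde P\to P$ with group
$$
\Lambda_J=\langle\tau\rangle\times\Gamma_J,
$$
where $\Gamma_0$ is trivial.

Let $V_J$ be the space of functions $\Gamma_J\to\mathbb R^3$ with the normalized $L^2$ norm. Let $\tau$ act on it by $-1$ and $\Gamma_J$ by translations. Denote its unit sphere by $S_J$, and put
$$
\mathcal M(P)=\operatorname{Map}_{\Lambda_J}(\widetilde P,\widehat S_J).
$$
Call $P$ *obstructed* if $\mathcal M(P)=\varnothing$. In that case there is no equivariant map $\widetilde P\to V_J\setminus\{0\}$.

The space $\mathbb RP^3$, $0$-marked by the identity, is obstructed. To see this, let $t$ generate $H^1(BC_2;\mathbb F_2)$. The Borel cohomology of $\widehat S_0$ is $H^*(\mathbb RP^2;\mathbb F_2)$, in which $t^3=0$. The Borel cohomology of $S^3$ is $H^*(\mathbb RP^3;\mathbb F_2)$, in which $t^3\ne0$. So there is no equivariant map $S^3\to\widehat S_0$.

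**Lemma 4.2.** *Let a $J$-marked space $P$ be the union, with the weak topology, of compact polyhedra $P_1\subset P_2\subset\cdots$. If $P$ is obstructed, so is some $P_k$.*

*Proof.* Let $T_k$ be the $k$th stage of the tower for $\widehat S_J$. The Kan complexes
$$
M_k=\operatorname{Map}_{\Lambda_J}(\widetilde P_k,T_k)
$$
form a tower of Kan fibrations. Its limit is $\mathcal M(P)$, because every singular simplex of $\widetilde P$ lies in some $\widetilde P_k$.

Each $\widetilde P_k$ is a finite free $\Lambda_J$-complex, and $T_k$ has finite homotopy groups. By induction over the orbits of cells, $\pi_0M_k$ is finite. If no $P_k$ is obstructed, these finite sets are all nonempty, so there is a compatible sequence of components. Path lifting gives a compatible sequence of vertices. Hence $\mathcal M(P)\neq\varnothing$. $\square$

**Lemma 4.3.** *Let $P$ be an obstructed $J$-marked compact polyhedron. For some finite $d$, the space $P\times\mathbb RP^d$ is an obstructed $(J+1)$-marked space, where $\ell_{J+1}$ is the second projection.*

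*Proof.* We have $\Lambda_{J+1}=\Lambda_J\times C_2$, and the fixed set of the last factor in $S_{J+1}$ is $S_J$. The equivalence in (H2) is $\Lambda_J$-equivariant by naturality. Therefore
$$
\mathcal M(P\times\mathbb RP^\infty)
=\operatorname{Map}_{\Lambda_J}\bigl(\widetilde P,\operatorname{Map}_{C_2}(S^\infty,\widehat S_{J+1})\bigr)
\simeq\operatorname{Map}_{\Lambda_J}(\widetilde P,\widehat S_J)=\varnothing .
$$
Now apply Lemma 4.2. $\square$

From now on $L$ denotes either $K(\mathbb Z/2,1)$ or $K(\mathbb Z[\tfrac12],1)$, realized as a countable simplicial complex. The second has the mod 2 homology of a point. By (H1) and (H2), in both cases
$$
\widehat S_J\to\operatorname{Map}(L,\widehat S_J)\quad\text{is a weak equivalence.}
\tag{4.1}
$$

**Lemma 4.4.** *Let $P$ be an obstructed $J$-marked compact polyhedron, let $A\subset P$ be closed, and let $f:A\to L$ be a map. There are a compact polyhedron $P'$ and a surjection $\rho:P'\to P$ such that $P'$ is obstructed for the pulled-back marking, and $f\rho:\rho^{-1}(A)\to L$ extends over $P'$.*

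*Proof.* Extend $f$ over a neighbourhood of $A$. In a fine triangulation, write $P=P^0\cup P^1$ as a union of subcomplexes, where the extension is defined on $P^0$ and $A\cap P^1=\varnothing$. After further subdivision, let $h:P^0\to L$ be a simplicial approximation of the extension.

Write $L$ as an increasing union of nonempty finite subcomplexes $L_k$ containing $h(P^0)$. Consider the compact polyhedra
$$
P_k=\operatorname{graph}(h)\cup(P^1\times L_k)\subset P\times L_k .
$$
Let $P_\infty$ be their union, marked through the projection $\rho:P_\infty\to P$.

The space $P$ is the homotopy pushout of $P^0\leftarrow P^0\cap P^1\to P^1$. The space $P_\infty$ is the homotopy pushout of
$$
P^0\longleftarrow P^0\cap P^1\xrightarrow{\ b\mapsto(b,h(b))\ }P^1\times L .
$$
The map $\rho$ is the identity on the first two terms and the projection on the third. By (4.1), the map
$$
\mathcal M(P^1)\to\mathcal M(P^1\times L)
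=\operatorname{Map}_{\Lambda_J}\bigl(\widetilde{P^1},\operatorname{Map}(L,\widehat S_J)\bigr)
$$
is a weak equivalence. Hence so is $\mathcal M(P)\to\mathcal M(P_\infty)$, and $P_\infty$ is obstructed.

By Lemma 4.2, some $P'=P_k$ is obstructed. It maps onto $P$. On $\rho^{-1}(A)$, the second projection $P'\to L$ equals $h\rho$, which is homotopic to $f\rho$. By the homotopy extension theorem, $f\rho$ extends over $P'$. $\square$

### 4.3. Proof of Proposition 4.1

We build an inverse sequence $B_0\leftarrow B_1\leftarrow\cdots$ of obstructed marked compact polyhedra with surjective bonding maps. Start with $B_0=\mathbb RP^3$. At odd steps apply Lemma 4.3. At even steps apply Lemma 4.4, according to the following schedule.

Once $B_j$ is constructed, fix a triangulation of it. Consider the triples $(A,L,f)$ in which $A$ is a subcomplex of an iterated barycentric subdivision, $L$ is one of our two complexes, and $f:A\to L$ runs through representatives of the homotopy classes. There are countably many such triples. Reserve for each $j$ an infinite set of even steps later than $j$, with these sets pairwise disjoint. At the steps reserved for $j$, apply Lemma 4.4 in turn to the pull-backs of these triples.

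Let $B=\varprojlim B_j$. The markings give maps $\ell_a:B\to\mathbb RP^{d_a}$ for all $a\ge0$.

*Cohomological dimension.* Let $F\subset B$ be closed and let $f:F\to L$ be a map. The set $F$ is the inverse limit of its images $F_j\subset B_j$. So, for some $j$, the map $f$ is homotopic to the pull-back of a map $F_j\to L$. That map extends over a neighbourhood of $F_j$, and hence over one of the listed subcomplexes $A\supset F_j$. By the construction and the homotopy extension theorem, $f$ extends over $B$.

Thus $\dim_{\mathbb Z/2}B\le1$ and $\dim_{\mathbb Z[1/2]}B\le1$. Bockstein's inequality gives $\dim_{\mathbb Z/2^\infty}B\le\dim_{\mathbb Z/2}B\le1$; see [D2, §§1–2]. The coefficient sequence
$$
0\to\mathbb Z\to\mathbb Z[\tfrac12]\to\mathbb Z/2^\infty\to0
$$
now shows that $\check H^3(B,F;\mathbb Z)=0$ for every closed $F$. Hence $\dim_{\mathbb Z}B\le2$.

*The orbit property.* We have $E=\varprojlim\widetilde B_j$, with surjective equivariant projections. Suppose that $\varphi:E\to\mathbb R^3$ satisfies $\varphi\tau=-\varphi$ and does not vanish identically on any $\Gamma$-orbit. Then $\max_\gamma|\varphi(\gamma y)|$ has a positive lower bound on $E$.

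Approximate $\varphi$ uniformly by a map factoring through some $\psi:\widetilde B_j\to\mathbb R^3$, and replace $\psi$ by $(\psi-\psi\tau)/2$. Say $B_j$ is $J$-marked. If the approximation is close enough, then
$$
y\longmapsto\bigl(\gamma\mapsto\psi(\gamma y)\bigr)
$$
is a $\Lambda_J$-equivariant map $\widetilde B_j\to V_J\setminus\{0\}$. This is impossible, since $B_j$ is obstructed. $\square$

### 4.4. Proof of Theorem B

Take $B$ and $E$ from Proposition 4.1. Apply Theorem 2.1 with $\Theta=\mathbb N$, with $p_a=x_a$ for $a\ge1$, and with the projection $q:E\to B$. We obtain
$$
U\xrightarrow{\sigma}X\xrightarrow{\pi}B
$$
with $X$ w.i.d. By (a), the set $U$ meets every $\Gamma$-orbit. By (b), $\tau U=U$ and $\sigma\tau=\sigma$. By (c), the map $\pi$ is light. A light map of compacta cannot lower cohomological dimension [DU], so
$$
\dim_{\mathbb Z}X\le\dim_{\mathbb Z}B\le2 .
$$

Suppose $\dim X\le2$. Then every rank 3 real vector bundle over $X$ has a nowhere zero section. Apply this to the sum of three copies of the line bundle classified by $\ell_0\pi$. We get a map
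$$
\psi:\{(x,x_0)\in X\times S^3:\ [x_0]=\ell_0\pi(x)\}\to\mathbb R^3\setminus\{0\}
$$
with $\psi(x,-x_0)=-\psi(x,x_0)$.

Define $\varphi(y)=\psi(\sigma(y),x_0(y))$ on $U$. Then $\varphi\tau=-\varphi$. Extend $\varphi$ to a map $E\to\mathbb R^3$ and replace the extension by $(\varphi-\varphi\tau)/2$, which does not change it on $U$. The result has no zero on $U$, so it does not vanish identically on any orbit. This contradicts Proposition 4.1.

Hence $\dim X>2\ge\dim_{\mathbb Z}X$. By Alexandroff's theorem, $\dim=\dim_{\mathbb Z}$ for finite-dimensional compacta, so $\dim X=\infty$. Since $\dim_{\mathbb Z}X\le1$ would imply $\dim X\le1$, we have $\dim_{\mathbb Z}X=2$.

By the Edwards–Walsh resolution theorem ([Wa]; [D2, Theorem 8.5]), there is a cell-like map $\alpha:Z\to X$ from a compactum with $\dim Z\le2$. Embed $Z$ in $S^5$ and form the compactum $X^*=S^5\cup_\alpha X$. The quotient map $S^5\to X^*$ is cell-like, and $X^*\supset X$ is infinite-dimensional.

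It remains to check that $X^*$ is w.i.d. Given a sequence of pairs in $X^*$, finitely many of them have partitions whose intersection misses $X$. This intersection is a compact subset of $X^*\setminus X\cong S^5\setminus Z$, so it has dimension at most 5. The next six pairs therefore have partitions that make the total intersection empty. $\square$

## 5. Proof of Corollary C

**(1)** By Theorem A there is a light surjection $\sigma:Z\to X$ of compacta with $Z$ strongly infinite-dimensional and $X$ w.i.d. We recall the standard argument that $X$ is then not a $C$-space.

Let $(A_i^-,A_i^+)$ be a sequence of pairs of disjoint closed sets in $Z$. The map $\sigma$ is closed and light. So, for each $i$, there is an open cover $\mathcal U_i$ of $X$ such that the preimage of each member is a disjoint union of two open sets, one missing $A_i^+$ and the other missing $A_i^-$.

If $X$ were a $C$-space, disjoint refinements of the $\mathcal U_i$ would give open sets $O_i^\pm$ covering $Z$ with
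$$
O_i^-\cap O_i^+=O_i^-\cap A_i^+=O_i^+\cap A_i^-=\varnothing .
$$
Take a finite subcover, indexed by $i\le N$, and shrink it to a closed cover by sets $F_i^\pm\subset O_i^\pm$. Urysohn functions equal to $\pm1$ on $A_i^\pm\cup F_i^\pm$ satisfy (1.1). Then $Z$ would be w.i.d., a contradiction.

**(2)** We adapt the method of [RSW] and [Le]. Let $X$ be as in (1), and let $(\mathcal U_i)$ witness the failure of property $C$. For $I\subset\mathbb N$, call a subset of $X$ *$I$-small* if it is covered by disjoint open families $\mathcal V_i$ refining $\mathcal U_i$, $i\in I$. Thus $X$ is not $\mathbb N$-small. If $I$ is infinite, every finite-dimensional closed subset is $I$-small. This is because such a subset is a $C$-space, and disjoint relatively open families in a metric space extend to disjoint open families.

Split $\mathbb N$ into infinite sets $N_0,N_1,\dots$. Fix a countable base of $X$, a dense sequence $(h_k)_{k\ge1}$ in $C(X,[0,1])$, and pairwise disjoint nonempty open intervals $J_m\subset(\frac13,\frac23)$. For $k\ge1$, list as $O_{k,1},O_{k,2},\dots$ the finite unions of basic sets that are $N_k$-small. Every compact $N_k$-small set lies in one of them. The open set
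$$
O_k=\bigcup_m\bigl(O_{k,m}\cap h_k^{-1}(J_m)\bigr)
$$
is $N_k$-small, being a disjoint union of open $N_k$-small sets.

Put $X'=X\setminus\bigcup_{k\ge1}O_k$. This is a w.i.d. compactum. It is not $N_0$-small, since otherwise $X$ would be $\mathbb N$-small. Hence $X'$ is infinite-dimensional.

Let $F\subset X'$ be closed and finite-dimensional. For every $k\geq1$ there is $m$ with $F\subset O_{k,m}$, and then $h_k(F)$ misses $J_m$. If $F$ contained a nondegenerate continuum, some $h_k(F)$ would contain $[\frac13,\frac23]$. So $F$ contains no such continuum, and $\dim F\le0$. $\square$

## 6. Proof of Theorem D

We use the terminology of [TW] and [VW]. The only fact needed from the definitions is this: if $T$ is a compact AR and $E$ is a fibrewise retract of $B\times T$, then $E\to B$ is a compact AR-fibration.

The implication (1)$\Rightarrow$(2) is proved in [VW, §3], and (2)$\Rightarrow$(3) is immediate. Suppose that $B$ is not a $C$-space. We construct a counterexample to (3). The use of cones over discrete sets to test property $C$ is in the spirit of [U1].

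Let $(\mathcal U_i)$ witness the failure of property $C$. For each $i$ choose a finite partition of unity $\lambda_{i1},\dots,\lambda_{im_i}$ whose cozero sets refine both $\mathcal U_{2i-1}$ and $\mathcal U_{2i}$. Let $T_i\subset[0,1]^{m_i}$ be the tree of points with at most one nonzero coordinate. Put $T=\prod_iT_i$, a compact AR, and
$$
E=\{(b,x)\in B\times T:\ x_{ij}\le\lambda_{ij}(b)\text{ for all }i,j\}.
$$
The formula $x_{ij}\mapsto\min\{x_{ij},\lambda_{ij}(b)\}$ defines a fibrewise retraction onto $E$. Each fibre of $E\to B$ is a countably infinite product of nondegenerate finite trees. By West's theorem [We], a countably infinite product of nondegenerate compact contractible polyhedra is homeomorphic to $Q$. So all fibres are Hilbert cubes.

*The fibration has no two disjoint sections.* Suppose $b\mapsto(b,x(b))$ and $b\mapsto(b,x'(b))$ are disjoint sections. Put
$$
\mathcal V_{2i-1}=\bigl\{\{b:x_{ij}(b)>0\}:j\le m_i\bigr\},\qquad
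\mathcal V_{2i}=\bigl\{\{b:x'_{ij}(b)>0\}:j\le m_i\bigr\}.
$$
Each $\mathcal V_n$ is a disjoint open family refining $\mathcal U_n$. Together they cover $B$, because $x(b)$ and $x'(b)$ cannot both be zero. This contradicts the choice of $(\mathcal U_n)$.

*If it were locally trivial, it would have two disjoint sections.* Cover $B$ by closed sets $F_1,\dots,F_r$ with closed neighbourhoods $F_k'$ over which $E$ is trivial. Start with $s=s'$ equal to the zero section. Suppose inductively that $s$ and $s'$ differ at every point of $F_1\cup\dots\cup F_{k-1}$.

Choose $\lambda:B\to[0,1]$ equal to 1 on $F_k$ and to 0 outside the interior of $F_k'$. In a trivialization $F_k'\times[0,1]^{\mathbb N}$, replace the $n$th coordinates $s_n$ and $s_n'$ by
$$
(1-\lambda)s_n\qquad\text{and}\qquad(1-\lambda)s_n'+\lambda .
$$
The new sections differ on $F_k$. For large $n$ they are uniformly close to the old ones, so they still differ on the compact set $F_1\cup\dots\cup F_{k-1}$. After $r$ steps the sections are disjoint.

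Thus $E\to B$ is not locally trivial, which proves (3)$\Rightarrow$(1). The last assertion of Theorem D follows from Corollary C(1). $\square$
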